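\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\N}{\mathcal N}
\newcommand{\K}{\mathcal K}
\newcommand{\z}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\newcommand{\iu}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Eigenvector statistics of L\'evy matrices throughout the delocalized phase}
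\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limiting joint law of the entries of individual eigenvectors of an $\alpha$-L\'evy matrix, for every $\alpha\in(0,2)$ and at every energy in the delocalized phase. This phase is the whole real line when $\alpha\ge1$. The entries converge, in distribution and in moments, to independent Gaussians multiplied by random scales, which are given by boundary values of a tree resolvent. The eigenvectors may have different energies, and the matrix entries need only have a regularly varying tail. We also treat projections on general directions, and show that the range of energies is optimal. Earlier results required small energies, symmetric entries, and $\alpha$ outside a non-explicit countable set.
\end{abstract}

\maketitle
{\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

An eigenvector of an $N\times N$ matrix from the Gaussian Orthogonal Ensemble (GOE) is uniformly distributed on the sphere. Any fixed number of its entries, multiplied by $\sqrt N$, are therefore asymptotically independent Gaussians. The same is true for Wigner matrices. This was proved under moment matching conditions in \cite{KY,TV2}, and without them by Bourgade and Yau \cite{BY}. Later works treated sparse graphs \cite{BHY} and the joint law of several entries of several eigenvectors \cite{MY,BL}.

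\emph{L\'evy matrices}, introduced by Cizeau and Bouchaud \cite{CB}, are symmetric matrices whose entries have a tail of index $\alpha\in(0,2)$. Their spectral distribution converges to a heavy-tailed measure $\mu_\alpha$ \cite{BAG}. Their diagonal resolvent entries converge to a random variable $R_\star(z)$, defined on an infinite tree \cite{BCC}. The eigenvectors are predicted to be delocalized at all energies if $\alpha\ge1$, and up to a mobility edge if $\alpha<1$ \cite{TBT}. Following partial results in \cite{BG1,BG2}, complete delocalization was shown in \cite{ALY} at nonzero energies for $\alpha>1$, and at small energies for $\alpha$ outside a countable set $\mathcal A$. Aggarwal, Bordenave, and Lopatto \cite{ABL} studied the transition for $\alpha<1$ through the behavior of $\Im R_\star(E+\iu\eta)$ as $\eta$ tends to $0$.

The law of the eigenvector entries was found by Aggarwal, Lopatto, and Marcinek \cite{ALM}. They showed that $Nu_k(i)^2$ converges in moments to $\N^2\,\U_\star(E)$. Here $E$ is the energy of the eigenvector $u_k$, $\N$ is a standard Gaussian, and $\U_\star(E)$ is an independent, normalized limit point of $\Im R_\star(E+\iu\eta)$. They allowed several entries of one eigenvector, or one entry of several nearby eigenvectors. Marcinek and Yau \cite[Theorem 2.10]{MY} obtained the joint moments of several entries of several eigenvectors whose indices are within $N^{1/2}$ of each other. Both works assume that $\alpha\notin\mathcal A$, that $|E|$ is less than a non-explicit constant, and that the entries are symmetric perturbations of a stable law. Convergence in distribution was deduced in \cite{ALM} only for $\alpha>1$.

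This paper removes these restrictions. Let $\D$ be the set of energies at which $\Im R_\star(E+\iu\eta)$ does not tend to $0$. We prove the following for every $\alpha\in(0,2)$.
\begin{enumerate}
\item The set $\D$ is open and contains $0$, and it equals $\R$ if $\alpha\ge1$. On $\D$, the variable $\U_\star(E)$ is a true limit, so these variables are defined jointly in $E$.
\item Finitely many entries of finitely many eigenvectors, with arbitrary energies in $\D$, converge jointly in distribution and in moments. The matrix entries need not be symmetric, centered, or continuous.
\item The same description applies to projections on directions of unbounded support.
\item At every $E\notin\D$ the convergence in moments fails, and almost all eigenvectors with such energies satisfy $\sqrt Nu_k(i)\to0$.
\end{enumerate}

The proof has four steps. It uses neither the eigenvector moment flow nor an earlier local law.

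1. We show that the recursive equation for $R_\star$ has at most one non-real solution, also at real energies. This replaces the inversion of a linearized equation in \cite{BG2}, which is the source of the set $\mathcal A$ and of the restriction to small energies. We compare two solutions on the same tree, as in \cite{AB}. The use of hyperbolic distance follows \cite{FHS}, and the use of equality in a convexity inequality is in the spirit of \cite{ASW}.

2. Uniqueness, compactness, and a continuity argument give a local law on scales $N^{-1+\omega}$. As in \cite{BG1,ALY}, resolvent entries are bounded through the lower tail of the imaginary part of a Schur complement.

3. We resample a few small entries of the matrix, which hardly changes its law, and compare this perturbation with a small GOE matrix. The idea of matching small entries with Gaussians is from \cite{ALY}. The cutoff on eigenvalue gaps is from \cite{TV1}, and was used for eigenvectors in \cite{BHY,ALM}. Level repulsion comes from Minami's lemma, which was applied to Gaussian perturbations in \cite{APSSS}.

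4. The perturbed eigenvectors are almost invariant in law under rotations of narrow spectral subspaces of the unperturbed matrix. Hence they are conditionally Gaussian. Such statements were proved by other methods in \cite{BHY,MY,MV}. We apply the method of moments only conditionally, so the growth of the moments of $\U_\star(E)$ is irrelevant.

Section \ref{s:results} states the results, and Section \ref{s:proofs} derives them from the four steps. Section \ref{s:prelim} collects standard facts. Sections \ref{s:comparison} and \ref{s:gauss} carry out steps 3 and 4, and Sections \ref{s:scaling} and \ref{s:local} carry out steps 1 and 2.

\section{Results}\label{s:results}

\subsection{Definitions}
Fix $\alpha\in(0,2)$ and set $\beta=\alpha/2$. Let $\HH$ be the open upper half plane.

\begin{defn}\label{d:levy}
Let $\mathfrak z$ be a real random variable such that $\P(|\mathfrak z|>x)$ is regularly varying at infinity with index $-\alpha$. Set $a_N=\inf\{x:\P(|\mathfrak z|>x)\le 1/N\}$. An \emph{$\alpha$-L\'evy matrix} is an $N\times N$ symmetric matrix $H$ whose entries $(H_{ij})_{i\le j}$ are independent copies of $\mathfrak z/a_N$.
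\end{defn}

The entries considered in \cite{ALM,MY} satisfy $\P(|\mathfrak z|>x)\sim x^{-\alpha}$. They are covered by this definition, up to a scalar factor that does not affect eigenvectors.

For a symmetric matrix $M$, let $\lambda_1(M)\le\dots\le\lambda_N(M)$ be its eigenvalues and $u_1(M),\dots,u_N(M)$ corresponding orthonormal eigenvectors. We choose a uniformly random orthonormal basis in each eigenspace. In particular, the eigenvectors carry independent uniform signs. We write $u_k=u_k(H)$.

Let $\{\xi_k\}$ be a Poisson process on $(0,\infty)$ with intensity $\Lambda(d\xi)=\beta\xi^{-1-\beta}d\xi$. Consider the infinite rooted tree in which the squared weights of the edges from each vertex to its children form an independent copy of this process. Its weighted adjacency operator is essentially self-adjoint \cite{BCC}. Let $R_\star(z)$, for $z\in\HH$, be the diagonal entry of its resolvent at the root. By the Schur complement formula on the tree \cite[Theorem 4.1]{BCC},
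\begin{equation}\label{e:rde}
R_\star(z)=-\Big(z+\sum_k\xi_kR_k(z)\Big)^{-1}\qquad\text{for all }z\in\HH,
\end{equation}
where the functions $R_k$ are independent copies of $R_\star$, independent of $\{\xi_k\}$. The function $\E R_\star(z)$ is the Stieltjes transform of the probability measure $\mu_\alpha$, whose density we denote by $\varrho_\alpha$. Set $\gamma_k=\inf\{x:\mu_\alpha((-\infty,x])\ge k/N\}$.

\begin{defn}
The \emph{delocalized phase} $\D$ is the set of $E\in\R$ for which $\Im R_\star(E+\iu\eta)$ does not converge to $0$ in probability as $\eta$ tends to $0$.
\end{defn}

The following proposition is proved in Section \ref{s:scaling}.

\begin{prop}\label{p:boundary}
The following hold for every $\alpha\in(0,2)$.
\begin{enumerate}
\item The function $\tau(z)=\E[(\Im R_\star(z))^\beta]$ extends continuously to $\overline\HH$, and $\D=\{E\in\R:\tau(E)>0\}$.
\item The map $z\mapsto R_\star(z)$ extends to $\HH\cup\D$, continuously in $L^p$ for every $p<\infty$. For $E\in\D$, the variable $\Im R_\star(E)$ is positive and not constant, and $\pi\varrho_\alpha(E)=\E\Im R_\star(E)$.
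\item The open set $\D$ contains $0$. If $\alpha\ge1$, then $\D=\R$.
\end{enumerate}
\end{prop}

For $\alpha<1$, it is shown in \cite{ABL} that $\D$ is bounded and contains the energies where an explicit function $\lambda(E,\alpha)$ exceeds $1$. For $\alpha$ near $0$ or $1$, that work proves that there is a single mobility edge, so that $\D=(-E_{\rm mob},E_{\rm mob})$. We do not use these facts.

\begin{defn}
Set $\U_\star(E)=\Im R_\star(E)/(\pi\varrho_\alpha(E))$ for $E\in\D$, and $\U_\star(E)=0$ for $E\notin\D$. Let $\U_1,\U_2,\dots$ be independent copies of the process $\U_\star$. Let $(\N_{aj})_{a,j\ge1}$ be independent standard Gaussians, independent of the $\U_j$.
\end{defn}

\subsection{Results}

\begin{thm}\label{t:main}
Fix $\alpha\in(0,2)$, integers $n,m\ge1$, and energies $E_1,\dots,E_n\in\D$, not necessarily distinct. Let $k_a=k_a(N)$, $1\le a\le n$, be distinct indices with $\gamma_{k_a}\to E_a$. Then
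\begin{equation}\label{e:main}
\big(\sqrt N\,u_{k_a}(j)\big)_{a\le n,\,j\le m}\longrightarrow\big(\N_{aj}\,\U_j(E_a)^{1/2}\big)_{a\le n,\,j\le m}
\end{equation}
in distribution, and all mixed moments converge.
\end{thm}

By exchangeability, $1,\dots,m$ may be replaced by any distinct coordinates. The limit is non-Gaussian at every energy in $\D$, because $\U_\star(E)$ is not constant. The next result extends \eqref{e:main} to other directions.

\begin{thm}\label{t:directions}
Adopt the assumptions of Theorem \ref{t:main} and fix $A>0$. If $\mathfrak z$ is symmetric, let $\mathcal Q_N$ be the set of all unit vectors in $\R^N$. Otherwise, let it be the set of unit vectors $q$ with $|\sum_jq(j)|\le A$. The eigenvectors can be coupled with $(\N_{aj})$ and $(\U_j)$ so that, for every $a\le n$ and $p\ge1$,
\[
\lim_{N\to\infty}\sup_{q\in\mathcal Q_N}\E\Big|\sqrt N\langle q,u_{k_a}\rangle-\sum_{j=1}^Nq(j)\,\N_{aj}\,\U_j(E_a)^{1/2}\Big|^p=0.
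\]
\end{thm}

In particular, if $q\in\mathcal Q_N$ and $\|q\|_\infty\to0$, then the central limit theorem shows that the projections $\sqrt N\langle q,u_{k_a}\rangle$ converge to independent standard Gaussians.

At $E=0$ we obtain the explicit law found in \cite{ALM}, now in distribution and for all $\alpha$. Let $S$ be the positive stable variable with $\E e^{-xS}=e^{-x^\beta}$.

\begin{cor}\label{c:median}
If $k/N\to1/2$, then $Nu_k(1)^2$ converges in distribution and in moments to $\N^2/(\Gamma(1+2/\alpha)S)$, where $\N$ is a standard Gaussian independent of $S$.
\end{cor}

The last result shows that Theorem \ref{t:main} cannot be extended to any further energy.

\begin{thm}\label{t:sharp}
If $E\notin\D$, there is no index sequence for which $Nu_k(1)^2$ converges in moments to $\N_{11}^2\U_1(E)$. Moreover,
\begin{equation}\label{e:sharp}
\lim_{N\to\infty}\frac1N\sum_{k:\,\gamma_k\notin\D}\E\min\big\{Nu_k(1)^2,1\big\}=0.
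\end{equation}
\end{thm}

Thus convergence in distribution to the degenerate limit holds outside $\D$ for all but $o(N)$ indices. We do not prove it there for every index. Our results also give no rate of convergence.

\section{Proofs of main results}\label{s:proofs}

\subsection{Notation}
Constants $c,C>0$ may depend on all fixed parameters, and $N$ is always large. An event holds \emph{with overwhelming probability} if, for each $D>0$, its complement has probability at most $N^{-D}$ for large $N$. We fix $\eps=10^{-4}$, and $n,m,k_a,E_a$ as in Theorem \ref{t:main}.

Let $\one=(1,\dots,1)^*\in\R^N$. For a deterministic real sequence $\kappa=\kappa_N$, set
\[
X=H+\kappa\one\one^*,\qquad G(z)=(X-z)^{-1}.
\]
For $z=E+\iu\eta$ we write $|X-z|=((X-E)^2+\eta^2)^{1/2}$.

\subsection{Local law}
For $\z=(z_1,\dots,z_n)$, let $\nu_N(\z)$ be the empirical law of the $N$ vectors $(G_{jj}(z_a))_{a\le n}$. Let $\nu_\star(\z)$ be the law of $(R_\star(z_a))_{a\le n}$. We write $d(\nu,\nu')$ for the supremum of $|\int f\,d\nu-\int f\,d\nu'|$ over $1$-Lipschitz functions $f$ bounded by $1$. The next theorem is proved in Section \ref{s:local}.

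\begin{thm}\label{t:local}
Fix a compact set $\K\subset\HH\cup\D$, numbers $\omega,\varsigma\in(0,1)$, integers $n,p\ge1$, and any sequence $\kappa$. Set $\K_N=\{z\in\K:\Im z\ge N^{-1+\omega}\}$. With overwhelming probability, for all $z\in\K_N$ and $\z\in\K_N^n$,
\begin{equation}\label{e:bounds}
\max_j|G_{jj}(z)|\le(\log N)^C,\qquad\frac1N\sum_j|G_{jj}(z)|^p\le C_p,
\end{equation}
and
\begin{equation}\label{e:law}
d\big(\nu_N(\z),\nu_\star(\z)\big)\le\varsigma.
\end{equation}
\end{thm}

Let $J\subset\D$ be a finite union of disjoint compact intervals whose interior contains $E_1,\dots,E_n$. Partition $J$ into intervals $I_b$, $b\ge1$, with lengths in $[N^{-1+\eps},2N^{-1+\eps}]$. Let $P_b$ be the spectral projection of $X$ on $I_b$ and $d_b$ its rank, and let $P_0=1-\sum_{b\ge1}P_b$. With $\eta'=N^{-1+\eps/2}$, define
\[
U_b(j)=\frac{N}{d_b}P_b(j,j),\qquad\widehat U_a(j)=\frac{\Im G_{jj}(E_a+\iu\eta')}{\pi\varrho_\alpha(E_a)}.
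\]

\begin{cor}\label{c:good}
There is an event $\Omega$ of overwhelming probability, depending only on $X$, on which the following hold with $\psi=(\log N)^C$ and deterministic error terms.
\begin{enumerate}
\item We have $\lambda_{k_a}(X)=E_a+o(1)$.
\item If $\Re z\in J$ and $\Im z\ge\eta'$, then $\max_j(|X-z|^{-1})_{jj}\le\psi$.
\item We have $cN^\eps\le d_b\le CN^\eps$ and $\max_jU_b(j)\le\psi$. For each fixed $p$, the averages over $j$ of $U_b(j)^p$ and $\widehat U_a(j)^p$ are at most $C_p$.
\item The empirical law of $(\widehat U_a(j))_{a\le n}$ converges to the law of $(\U_\star(E_a))_{a\le n}$. If $b=b(N)$ satisfies $\dist(I_b,E_a)\to0$, then $N^{-1}\sum_j|U_b(j)-\widehat U_a(j)|\to0$.
\end{enumerate}
\end{cor}

\begin{proof}
Apply Theorem \ref{t:local} with $\omega=\eps/2$ and $\K=J+\iu[0,1]$, letting $\varsigma\to0$ and $p\to\infty$ slowly. Then $N^{-1}\tr G(z)-\E R_\star(z)\to0$ uniformly on $\K_N$. So the spectral distribution of $X$ converges weakly to $\mu_\alpha$. Since $\varrho_\alpha>0$ near $E_a$, this gives (1).

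Part (2) follows from \eqref{e:bounds}, the bound $|G_{jj}(z)|\le1/\Im z$, and
\[
\big(|X-E-\iu\eta|^{-1}\big)_{jj}\le\sqrt2\int_\eta^\infty\Im G_{jj}(E+\iu y)\,\frac{dy}y .
\]
Next, the indicator of an interval $I$, evaluated at $\lambda$, differs from its Poisson integral at height $\eta'$ by at most $C\eta'\sum_{e\in\partial I}|\lambda-e-\iu\eta'|^{-1}$. Hence (2) gives
\[
P_b(j,j)=\frac1\pi\int_{I_b}\Im G_{jj}(x+\iu\eta')\,dx+O(\psi\eta').
\]
Summing over $j$ gives $d_b=N|I_b|(\varrho_\alpha(x_b)+o(1))$ for any $x_b\in I_b$. So $U_b(j)$ is the average of $\Im G_{jj}(x+\iu\eta')$ over $x\in I_b$, divided by $\pi\varrho_\alpha(x_b)+o(1)$, up to a uniform error $o(1)$. Now (3) follows from \eqref{e:bounds}, after enlarging $\psi$.

The first claim in (4) follows from \eqref{e:law}. If $z,z'\in\K_N$ both tend to $E_a$, then \eqref{e:law} for pairs, \eqref{e:bounds}, and Proposition \ref{p:boundary} give $N^{-1}\sum_j|G_{jj}(z)-G_{jj}(z')|\to0$. This proves the second claim.
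\end{proof}

\subsection{Comparison}
Let $W$ be a GOE matrix independent of $H$, with entry variances $(1+\delta_{ij})/N$. Set $X_t=X+\sqrt t\,W$. The next theorem is proved in Section \ref{s:comparison}.

\begin{thm}\label{t:comparison}
There are deterministic sequences $\kappa$ and $t$, with $c\le tN^{1-10\eps}\le C$, such that the following holds. Fix $v_1,\dots,v_n\in\R^m\subset\R^N$. For every $f\in C^3([0,\infty)^n)$,
\[
\Big|\E f\Big(\big(N\langle v_a,u_{k_a}(H)\rangle^2\big)_{a}\Big)-\E f\Big(\big(N\langle v_a,u_{k_a}(X_t)\rangle^2\big)_{a}\Big)\Big|\le CN^{-\eps}\|f\|_{C^3}.
\]
\end{thm}

\subsection{Gaussian perturbation}
The next theorem is proved in Section \ref{s:gauss}.

\begin{thm}\label{t:gauss}
With this choice of $\kappa$ and $t$, the convergence in distribution \eqref{e:main} holds for the eigenvectors of $X_t$. Moreover, for every integer $p\ge1$,
\begin{equation}\label{e:truncated}
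\E\min\big\{Nu_{k_a}(X_t)(1)^2,\,N^{\eps/2p}\big\}^p\le C_p.
\end{equation}
\end{thm}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since the signs of the eigenvectors are independent and uniform,
\[
\E\exp\Big(\iu\sqrt N\sum_a\langle v_a,u_{k_a}\rangle\Big)=\E\prod_a\cos\big(\sqrt N\langle v_a,u_{k_a}\rangle\big),
\]
and likewise for $X_t$. The function $\cos\sqrt y$ has bounded derivatives on $[0,\infty)$. So Theorems \ref{t:comparison} and \ref{t:gauss} give convergence in distribution.

For the moments, it suffices to bound $\E(Nu_{k_a}(1)^2)^p$ for each integer $p$. Set $T=N^{\eps/2p}$. We have $Nu_k(1)^2\le N\eta\Im(H-\lambda_k(H)-\iu\eta)^{-1}_{11}$ for every $\eta>0$. Thus Theorem \ref{t:local} and Corollary \ref{c:good}(1), with $\kappa=0$ and $\omega=\eps/4p$, show that $Nu_{k_a}(1)^2\le T/2$ with overwhelming probability. The variable is always at most $N$.

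Choose a smooth $f$ with $f(y)=y^p$ on $[0,T/2]$, $0\le f(y)\le\min\{y,T\}^p$, and $\|f\|_{C^3}\le CT^p=CN^{\eps/2}$. Theorem \ref{t:comparison} and \eqref{e:truncated} give the required bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:directions}]
Set $y(j)=(\sqrt Nu_{k_a}(j))_a$ and $\widehat y(j)=(\N_{aj}\U_j(E_a)^{1/2})_a$, with the two arrays initially independent. By exchangeability and Theorem \ref{t:main} with $m=2$, the empirical law of the $y(j)$ converges in probability to the law of $\widehat y(1)$. The same holds for the $\widehat y(j)$. All moments are bounded, so the Wasserstein distance between the two empirical laws tends to $0$ in mean. That is, there is a random permutation $\sigma$ with $\E N^{-1}\sum_j|y(j)-\widehat y(\sigma(j))|\to0$.

Relabel the pairs $(y(j),\widehat y(\sigma(j)))$ by an independent uniform permutation. If $\mathfrak z$ is symmetric, also multiply each pair by an independent uniform sign. This preserves the law of each array. For fixed $a$, the differences $\Delta(j)$ of the $a$-th components are now exchangeable, and $\E|\Delta(1)|^p\to0$ for all $p$ by interpolation.

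For even $p$, expand over partitions $\pi$ of $\{1,\dots,p\}$:
\[
\E\Big(\sum_jq(j)\Delta(j)\Big)^p=\sum_\pi c_\pi(q)\,\E\prod_{B\in\pi}\Delta(j_B)^{|B|},\qquad c_\pi(q)=\sum_{j_B\text{ distinct}}\ \prod_{B\in\pi}q(j_B)^{|B|}.
\]
Each expectation on the right is at most $\E|\Delta(1)|^p$ in absolute value. By inclusion and exclusion, $c_\pi(q)$ is a fixed polynomial in the sums $\sum_jq(j)^r$. It is therefore bounded if $|\sum_jq(j)|\le A$. In the symmetric case, partitions with a singleton contribute $0$, and $|c_\pi(q)|\le1$ for the others.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:median}]
The measure $\mu_\alpha$ is symmetric and has positive density near $0$, so $\gamma_k\to0$. Apply Theorem \ref{t:main} and \eqref{e:median} below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sharp}]
The first claim holds because $\E Nu_k(1)^2=1$ by exchangeability, while $\U_1(E)=0$.

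For \eqref{e:sharp}, take $\kappa=0$. By Theorem \ref{t:local} at fixed $z\in\HH$, the entry $G_{11}(z)$ converges in law to $R_\star(z)$, and the spectral distribution $\mu_H$ converges to $\mu_\alpha$. Fix $A\ge1$ and $\eta\in(0,1)$. Let $\mathcal E$ be a maximal $\eta$-separated subset of $[-A,A]\setminus\D$, and set $I_E=[E-2\eta,E+2\eta]$ for $E\in\mathcal E$. By convergence of quantiles, all but $o(N)$ of the indices with $\gamma_k\in[-A,A]\setminus\D$ have $\lambda_k(H)\in\bigcup_EI_E$, with probability tending to $1$. For each $E\in\mathcal E$,
\[
\frac1N\sum_{\lambda_k(H)\in I_E}\min\{Nu_k(1)^2,1\}\le\min\big\{5\eta\Im G_{11}(E+\iu\eta),\,\mu_H(I_E)\big\}.
\]
As $N\to\infty$, the expectation of the right side is at most $(5\eta)^\beta\tau(E+\iu\eta)\mu_\alpha(I_E)^{1-\beta}+o(1)$. The intervals have bounded overlap, and $\eta|\mathcal E|\le3A$. By H\"older's inequality, the limit superior in \eqref{e:sharp} is thus at most
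\[
CA^\beta\max_{E\in\mathcal E}\tau(E+\iu\eta)+\mu_\alpha(\R\setminus[-A,A]).
\]
Let $\eta\to0$, using Proposition \ref{p:boundary}(1), and then let $A\to\infty$.
\end{proof}

\section{Preliminary results}\label{s:prelim}

\subsection{Resolvent estimates}
Let $G$ be the resolvent of a real symmetric matrix at $z=E+\iu\eta$. The Ward identity reads $\sum_j|G_{ij}|^2=\Im G_{ii}/\eta$. Removing row and column $i$ changes $G_{jj}$ by $G_{ij}^2/G_{ii}$. So the resolvent $G^{(T)}$ of the minor with the indices in $T$ removed satisfies
\begin{equation}\label{e:minor}
\sum_{j\notin T}\big|G_{jj}-G^{(T)}_{jj}\big|\le|T|/\eta.
\end{equation}
A rank one perturbation changes $G$ by a matrix of rank at most one and norm at most $2/\eta$. The new resolvent $G'$ therefore satisfies
\begin{equation}\label{e:rank}
\sum_j|G_{jj}-G'_{jj}|\le2/\eta.
\end{equation}

\subsection{Heavy tails and Poisson sums}
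We use the standard theory of regular variation \cite[Chapter 1]{BGT}. For fixed $x>0$,
\begin{equation}\label{e:karamata}
N\P(|H_{12}|>x)\to x^{-\alpha},\qquad N\E\big[H_{12}^2;|H_{12}|\le x\big]\to\frac{\alpha}{2-\alpha}x^{2-\alpha}.
\end{equation}
Also $a_N=N^{1/\alpha+o(1)}$, so $a_NN^{-1/2}\to\infty$. Potter's bounds then give the first estimate in
\begin{equation}\label{e:potter}
N\P(x<|H_{12}|\le2x)\ge cx^{-\beta}\quad\text{for }N^{-1/2}\le x\le3,\qquad\E\min\{|H_{12}|,1\}=o(N^{-1/2}).
\end{equation}
The second follows from $\E|\mathfrak z|^s<\infty$ for some $s\in(\beta,\min\{1,\alpha\})$.

If the $y_k\ge0$ are i.i.d.\ and independent of $\{\xi_k\}$, then Campbell's formula gives
\begin{equation}\label{e:stable}
\sum_k\xi_ky_k\overset{d}=\big(\Gamma(1-\beta)\E y_1^\beta\big)^{1/\beta}S.
\end{equation}
The variable $S$ has a bounded continuous density, which is positive on $(0,\infty)$. We have $\E S^p<\infty$ for all real $p<\beta$. Markov's inequality applied to its Laplace transform gives
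\begin{equation}\label{e:lowertail}
\P(S\le x)\le\exp\big(-cx^{-\beta/(1-\beta)}\big).
\end{equation}
We also use the Mecke formula \cite[Theorem 4.1]{LP}. For a Poisson process $\Xi$ of intensity $\lambda$ and $g\ge0$, it states that $\E\sum_{x\in\Xi}g(x,\Xi\setminus\{x\})=\int\E g(x,\Xi)\lambda(dx)$.

\subsection{Random matrix estimates}

\begin{lem}[\cite{Tr}]\label{l:tropp}
Let the $Y_l$ be independent, centered, symmetric $N\times N$ matrices with $\|\sum_l\E Y_l^2\|\le v$. Suppose that $\|Y_l\|\le K$ for all $l$, or that each $Y_l$ is a Gaussian multiple of a fixed matrix, in which case set $K=0$. Then $\P(\|\sum_lY_l\|\ge x)\le2N\exp(-x^2/(2v+Kx))$.
\end{lem}

\begin{lem}[\cite{Mi,GV}]\label{l:minami}
Let $M$ be the sum of a fixed real symmetric matrix and a diagonal matrix whose entries are i.i.d.\ with density bounded by $K$. For $z\in\HH$, every principal $2\times2$ minor of $\Im(M-z)^{-1}$ has expectation at most $\pi^2K^2$.
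\end{lem}

\begin{lem}[\cite{CS}]\label{l:haar}
Let $O$ be a Haar orthogonal $d\times d$ matrix, and let $Z$ have independent centered Gaussian entries of variance $1/d$. For fixed $q$ and any $x_s,x_s'\in\R^d$,
\[
\Big|\E\prod_{s=1}^q\langle x_s,Ox_s'\rangle-\E\prod_{s=1}^q\langle x_s,Zx_s'\rangle\Big|\le C_qd^{-q/2-1}\prod_{s=1}^q\|x_s\|\|x_s'\|.
\]
\end{lem}

The last lemma is the leading order asymptotics of the orthogonal Weingarten function.

\section{Comparison}\label{s:comparison}

\subsection{Resampling}
Set $\delta=N^{-1/20}$ and $\mathfrak p=N^{-2+10\eps}\delta^{-2}$. For $i\le j$, let $\chi_{ij}$ be Bernoulli with mean $\mathfrak p$, and let $b_{ij}$ have the law of $H_{12}$ conditioned on $\delta<|H_{12}|\le2\delta$. These variables are independent of each other and of $H,W$. Define symmetric matrices by
\[
H'_{ij}=(1-\chi_{ij})H_{ij}+\chi_{ij}b_{ij},\qquad A_{ij}=\chi_{ij}b_{ij}-\kappa,\qquad B_{ij}=\chi_{ij}H_{ij},
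\]
where we choose
\[
\kappa=\mathfrak p\,\E b_{12},\qquad t=N\E A_{12}^2.
\]
Then $c\le tN^{1-10\eps}\le C$ and $H'=X+A-B$. The matrix $A$ is centered and independent of $X$, and $|A_{ij}|\le4\delta$.

By \eqref{e:potter}, the $\chi^2$-divergence of the law of $H'_{12}$ from that of $H_{12}$ is at most $CN\mathfrak p^2$. Hence the divergence between the laws of the matrices is at most $CN^3\mathfrak p^2$, and
\begin{equation}\label{e:tv}
d_{\rm TV}(H,H')\le N^{-1/4}.
\end{equation}
Also $\E\sum_{i,j}\min\{|B_{ij}|,1\}\le N^{3/2}\mathfrak p$ by \eqref{e:potter}. Markov's inequality gives
\begin{equation}\label{e:B}
\P\Big(\sum_{i,j}|B_{ij}|\ge N^{-1/4}\Big)\le N^{-1/8}.
\end{equation}

\subsection{Relative bounds}
In this subsection and the next, we condition on a realization of $X$ in $\Omega$. Set
\[
\eta=N^{-1+12\eps},\qquad\eta_1=N^{-1-38\eps},\qquad\eta_0=N^{-1-45\eps},
\]
and
\[
\ell_a=\lambda_{k_a}(X),\qquad z_a=\ell_a+\iu\eta,\qquad L_a=|X-z_a|,\qquad\|V\|_*=\max_a\|L_a^{-1/2}VL_a^{-1/2}\|.
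\]
By Corollary \ref{c:good}, $(L_a^{-1})_{jj}\le\psi$ for all $j$. Hence
\begin{equation}\label{e:entrynorm}
\|V\|_*\le\psi\sum_{i,j}|V_{ij}|.
\end{equation}
If $V$ is real symmetric and $\|V\|_*\le1/4$, then
\begin{equation}\label{e:relative}
|\lambda_{k_a}(X+V)-\ell_a|\le\eta\|V\|_*,\qquad\big\|L_a^{1/2}(X+V-z_a)^{-1}L_a^{1/2}\big\|\le2.
\end{equation}
Indeed, put $s=\|V\|_*$. Then $X-sL_a\le X+V\le X+sL_a$, and the functions $x\mapsto x\pm s|x-z_a|$ are increasing. This gives the first bound. The second holds because $(X-z_a)L_a^{-1}$ is unitary.

\begin{lem}\label{l:hybrid}
Let $V$ be symmetric, with each entry $V_{ij}$, $i\le j$, equal to $A_{ij}$, $\sqrt tW_{ij}$, or $0$ according to a deterministic pattern. Then $\|V\|_*\le N^{-\eps/2}$ with overwhelming probability, uniformly in $X$ and the pattern.
\end{lem}

\begin{proof}
Let $E^{ij}$ have entries $1$ at $(i,j)$ and $(j,i)$, and $0$ elsewhere. For a positive semidefinite matrix $Q$,
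\[
\sum_{i\le j}E^{ij}QE^{ij}=\tr Q+Q-\operatorname{diag}Q\le2\tr Q.
\]
Apply Lemma \ref{l:tropp} to $Y_{ij}=V_{ij}L_a^{-1/2}E^{ij}L_a^{-1/2}$, treating the Gaussian entries separately. Since $\E V_{ij}^2\le2t/N$, $\tr L_a^{-1}\le N\psi$, and $L_a\ge\eta$, we may take $v=4t\psi/\eta\le C\psi N^{-2\eps}$. For the bounded entries we may take $K=8\delta\psi$.
\end{proof}

Following \cite{TV1}, we measure the gaps around an eigenvalue by
\[
Q_k(M)=\eta_0^2\sum_{j\ne k}\big(\lambda_j(M)-\lambda_k(M)\big)^{-2}\in[0,\infty].
\]
Fix a smooth $\phi\colon[0,\infty]\to[0,1]$ equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty]$. Given $f$ with $\|f\|_{C^3}\le1$, define
\[
F(M)=f\Big(\big(N\langle v_a,u_{k_a}(M)\rangle^2\big)_a\Big)\prod_a\phi\big(Q_{k_a}(M)\big).
\]
This is a $C^3$ function on the space of symmetric matrices, and $|F|\le1$.

\begin{lem}\label{l:derivative}
Let $V,Y$ be real symmetric with $\|V\|_*\le1/4$. For $r\in\{1,2,3\}$, the derivatives of $F$ in the direction $Y$ satisfy $|\partial_Y^rF(X+V)|\le CN^{210\eps}\|Y\|_*^r$.
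\end{lem}

\begin{proof}
Set $M=X+V$. We may assume $Q_{k_a}(M)\le1$ for all $a$, since otherwise $F$ vanishes near $M$. Fix $a$ and drop it from the notation. Then $\lambda=\lambda_k(M)$ is at distance at least $\eta_0$ from the other eigenvalues.

Let $g(\zeta)=(M-\zeta)^{-1}$, and suppose that $\eta_0/4\le|\zeta-\lambda|\le\eta_0/2$. By \eqref{e:relative}, $|\zeta-z|\le3\eta$ and $\|L^{1/2}g(z)\|\le2\eta^{-1/2}$. The identity
\[
g(\zeta)=g(z)+(\zeta-z)g(z)^2+(\zeta-z)^2g(z)g(\zeta)g(z)
\]
then gives $\|L^{1/2}g(\zeta)L^{1/2}\|\le C\eta/\eta_0$. By a Neumann series, the same bound holds for $g_x(\zeta)=(M+xY-\zeta)^{-1}$, for all complex $x$ with $|x|\|Y\|_*\le c\eta_0/\eta$. In particular, all entries of $g_x(\zeta)$ are at most $C\psi\eta/\eta_0$.

For these $x$, the matrix $M+xY$ has exactly one eigenvalue $\lambda(x)$ inside the circle $|\zeta-\lambda|=\eta_0/2$, and $|\lambda(x)-\lambda|<\eta_0/4$. Integrate over this circle. The functions
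\[
-\frac N{2\pi\iu}\oint v^*g_x(\zeta)v\,d\zeta\qquad\text{and}\qquad\frac{\eta_0^2}{2\pi\iu}\oint\frac{\tr g_x(\zeta)}{(\zeta-\lambda(x))^2}\,d\zeta
\]
are analytic in $x$. For real $x$ they equal $N\langle v,u_k(M+xY)\rangle^2$ and $Q_k(M+xY)$. Both are bounded by $C\psi N\eta\le N^{13\eps}$. Since $\eta/\eta_0=N^{57\eps}$, Cauchy's estimates bound their $r$-th derivatives at $x=0$ by $CN^{70r\eps}\|Y\|_*^r$. The chain rule completes the proof.
\end{proof}

\subsection{Level repulsion}

\begin{lem}\label{l:repulsion}
For each $a$, we have $\P(Q_{k_a}(X_t)>1/2\mid X)\le CN^{-\eps}$.
\end{lem}

\begin{proof}
Drop the index $a$ and set $V=\sqrt tW$. By Lemma \ref{l:hybrid}, we may restrict to the event $\|V\|_*\le N^{-\eps/2}$. Write $\lambda_j=\lambda_j(X_t)$.

First suppose that $|\lambda_j-\lambda_k|\ge\eta_1$ for all $j\ne k$. Then $|\lambda_j-z|\le3(\eta/\eta_1)|\lambda_j-\lambda_k|$ for such $j$. By \eqref{e:relative}, $\sum_j|\lambda_j-z|^{-2}=\eta^{-1}\Im\tr(X_t-z)^{-1}\le2N\psi/\eta$. Thus $Q_k(X_t)\le18\psi N\eta(\eta_0/\eta_1)^2\le1/2$.

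Otherwise, two eigenvalues lie in $[x-\eta_1,x+\eta_1]$ for some $x\in\eta_1\mathbb Z$ with $|x-\ell|\le\eta/4$. Let $\Pi$ be the spectral projection of $X$ on $[\ell-\eta,\ell+\eta]$. Its rank is at most $2\eta\tr L^{-1}\le2\psi N\eta$. Let $u$ be the eigenvector of either eigenvalue $\lambda$. We have $|X-\lambda|\ge L/3$ on the range of $1-\Pi$, and $(X-\lambda)u=-Vu$. Therefore
\[
\tfrac13\|L^{1/2}(1-\Pi)u\|\le\|L^{-1/2}Vu\|\le\|V\|_*\big(\|L^{1/2}(1-\Pi)u\|+\sqrt{2\eta}\big),
\]
and so $\|(1-\Pi)u\|\le C\|V\|_*=o(1)$. It follows that the positive semidefinite matrix $\Pi\Im(X_t-x-\iu\eta_1)^{-1}\Pi$ has two eigenvalues larger than $1/(4\eta_1)$. The sum of its principal $2\times2$ minors is then at least $1/(16\eta_1^2)$.

In an eigenbasis of $X$, the matrix $W$ is again GOE. The diagonal entries of $V$ in this basis have density at most $N$. Condition on the off-diagonal entries and apply Lemma \ref{l:minami}. The expected sum of minors is at most $C(\psi N\eta)^2N^2$. Markov's inequality and a union bound over the $C\eta/\eta_1$ values of $x$ bound the probability by
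\[
C\psi^2(N\eta)^3N\eta_1=C\psi^2N^{-2\eps}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:comparison}}
We may assume $\|f\|_{C^3}\le1$. By \eqref{e:tv}, $\E F(H)=\E F(X+A-B)+O(N^{-1/4})$. Lemmas \ref{l:hybrid} and \ref{l:derivative}, together with \eqref{e:B} and \eqref{e:entrynorm}, give
\[
\E F(X+A-B)=\E F(X+A)+O(N^{-1/8}).
\]

Now condition on $X\in\Omega$ and replace the entries of $A$ by those of $\sqrt tW$, one at a time. At the step $(i,j)$, let $V$ be the current perturbation with that entry set to $0$. It is independent of $A_{ij}$ and $W_{ij}$. With overwhelming probability, $\|V\|_*\le1/8$, and both $|A_{ij}|$ and $\sqrt t|W_{ij}|$ are at most $1/(16\psi)$. On this event we expand $F(X+V+xE^{ij})$ to second order in $x$, using Lemma \ref{l:derivative} and \eqref{e:entrynorm} for the remainder.

The first two moments of $A_{ij}$ and $\sqrt tW_{ij}$ agree, except that the variances differ by $t/N$ when $i=j$. The third absolute moments sum to at most $C\delta Nt$. Hence
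\[
|\E F(X+A)-\E F(X_t)|\le CN^{210\eps}\psi^3(\delta Nt+t)\le N^{-\eps},
\]
and so $|\E F(H)-\E F(X_t)|\le CN^{-\eps}$.

Let $F_1$ be the function $F$ for $f=1$. Lemma \ref{l:repulsion} gives $\E[1-F_1(X_t)]\le CN^{-\eps}$. By the estimate just proved, the same bound holds for $H$. Removing the cutoff changes $F$ by at most $1-F_1$, and the theorem follows. \qed

\section{Gaussian perturbation}\label{s:gauss}

Throughout this section, fix a sequence of realizations of $X$ in $\Omega$. All estimates are uniform in this choice. We write $\mathbf u_a=u_{k_a}(X_t)$ and $\mathbf u=(\mathbf u_a)_{a\le n}$, and $\E_W$ denotes expectation over $W$ and the signs. We call the range of $P_b$, $b\ge1$, a \emph{block}.

\subsection{Approximate invariance}

\begin{lem}\label{l:invariance}
Fix $q$ and $D$. Let $O$ be an orthogonal matrix that preserves $q$ blocks and is the identity on their orthogonal complement. For every bounded measurable $\Psi$,
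\[
|\E_W\Psi(O\mathbf u)-\E_W\Psi(\mathbf u)|\le CN^{-3\eps}\E_W|\Psi(O\mathbf u)|+N^{-D}\|\Psi\|_\infty.
\]
\end{lem}

\begin{proof}
Set $\Delta=OXO^*-X$. On each block, $X$ is within $2N^{-1+\eps}$ of a scalar. Hence $\tr\Delta^2\le CN^{-2+3\eps}$. The vectors $O\mathbf u_a$ are eigenvectors of $OX_tO^*$, which has the law of $X+\Delta+\sqrt tW$. The density of this law with respect to that of $X_t$ is
\[
\mathcal L=\exp\Big(\frac N{2\sqrt t}\tr(W\Delta)-\frac N{4t}\tr\Delta^2\Big)=\exp\Big(g-\frac{\sigma^2}2\Big),
\]
where $g$ is a centered Gaussian of variance $\sigma^2=N\tr\Delta^2/(2t)\le CN^{-7\eps}$. Thus $\E\mathcal L^2\le2$, and $|\mathcal L-1|\le N^{-3\eps}$ with overwhelming probability. This gives the claim with $\E_W|\Psi(\mathbf u)|$ on the right side. Applying that bound to $|\Psi|$ shows that $\E_W|\Psi(\mathbf u)|\le2\E_W|\Psi(O\mathbf u)|+2N^{-D}\|\Psi\|_\infty$.
\end{proof}

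Define $y_a=\sqrt N(1-P_0)\mathbf u_a$, and the random covariance matrix
\[
\mathsf C_{(a,j),(a',j')}=\sum_{b\ge1}\langle\mathbf u_a,P_b\mathbf u_{a'}\rangle\,\frac N{d_b}P_b(j,j').
\]
Given $\mathbf u$, let $(Z_a(j))$ be a centered Gaussian array with covariance $\mathsf C$.

\begin{lem}\label{l:wick}
For fixed $q$, uniformly in $a_1,\dots,a_q$ and $j_1,\dots,j_q$,
\[
\E_W\prod_{s=1}^qy_{a_s}(j_s)=\E\prod_{s=1}^qZ_{a_s}(j_s)+O(N^{-\eps/2}).
\]
\end{lem}

\begin{proof}
The left side is the sum, over $\mathbf b=(b_1,\dots,b_q)$, of $\E_W\Psi_{\mathbf b}(\mathbf u)$, where
\[
\Psi_{\mathbf b}(\mathbf u)=\prod_s\big\langle\sqrt NP_{b_s}e_{j_s},P_{b_s}\mathbf u_{a_s}\big\rangle.
\]
The reflection $1-2P_b$ commutes with $X$, so it preserves the law of $\mathbf u$. Hence only tuples in which each block occurs an even number of times contribute. Since $\sum_b\|P_b\mathbf u_a\|^2\le1$, the Cauchy--Schwarz inequality gives
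\begin{equation}\label{e:tuples}
\sum_{\mathbf b\text{ even}}\ \prod_s\|P_{b_s}\mathbf u_{a_s}\|\le C_q.
\end{equation}

For an even tuple, let $O$ act by independent Haar matrices on the blocks that occur. We have $\|\sqrt NP_be_j\|^2=d_bU_b(j)\le d_b\psi$. H\"older's inequality and Lemma \ref{l:haar} then give
\[
\E_O|\Psi_{\mathbf b}(O\mathbf u)|\le C\psi^{q/2}\prod_s\|P_{b_s}\mathbf u_{a_s}\|.
\]
Average Lemma \ref{l:invariance} over $O$ and sum using \eqref{e:tuples}. We may thus replace $\Psi_{\mathbf b}(\mathbf u)$ by $\Psi_{\mathbf b}(O\mathbf u)$, with total error $O(\psi^{q/2}N^{-3\eps})$. By Lemma \ref{l:haar} and \eqref{e:tuples}, we may then replace the Haar matrices by independent Gaussian matrices $Z^{(b)}$ with entry variance $1/d_b$, with total error $O(\psi^{q/2}N^{-\eps})$.

Tuples that are not even contribute $0$ in the Gaussian model as well. Finally, the array $\sum_b\langle\sqrt NP_be_j,Z^{(b)}P_b\mathbf u_a\rangle$ has covariance $\mathsf C$.
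\end{proof}

\subsection{Proof of Theorem \ref{t:gauss}}
The unconditional law of $X_t$ is invariant under permutations. We may therefore replace the coordinates $1,\dots,m$ by a uniformly random tuple $\mathbf j=(j_1,\dots,j_m)$ of distinct coordinates, independent of everything else. We keep $X$ fixed as above.

By Weyl's inequality, $\|(X-\lambda_{k_a}(X))\mathbf u_a\|\le2\sqrt t\|W\|$. Call a block \emph{far} if $\dist(I_b,\lambda_{k_a}(X))\ge N^{-1/4}$. Since $\E\|W\|^2\le C$, Corollary \ref{c:good}(1) gives
\begin{equation}\label{e:mass}
\E_W\|P_0\mathbf u_a\|^2\le Ct,\qquad\E_W\sum_{b\text{ far}}\|P_b\mathbf u_a\|^2\le CtN^{1/2}=o(1).
\end{equation}

We claim that, in $L^p$ of the pair $(\mathbf j,W)$ for every $p$,
\begin{equation}\label{e:covariance}
\mathsf C_{(a,j_s),(a',j_{s'})}-\delta_{aa'}\delta_{ss'}\widehat U_a(j_s)\longrightarrow0.
\end{equation}
The weights $w_b=\langle\mathbf u_a,P_b\mathbf u_{a'}\rangle$ do not depend on $\mathbf j$. They satisfy $\sum_{b\ge0}|w_b|\le1$ and $\sum_{b\ge0}w_b=\delta_{aa'}$. Also $|NP_b(j,j')/d_b|^2\le U_b(j)U_b(j')$. By Corollary \ref{c:good}(3), the left side of \eqref{e:covariance} is bounded in every $L^p$. So it suffices to prove convergence in $L^1$.

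If $s\ne s'$, this follows from $\tr P_b^2=d_b$, which gives $\E_{\mathbf j}|NP_b(j_s,j_{s'})/d_b|^2\le2/d_b$. If $s=s'$, the left side of \eqref{e:covariance} equals
\[
\sum_{b\ge1}w_b\big(U_b(j_s)-\widehat U_a(j_s)\big)-w_0\widehat U_a(j_s).
\]
The far blocks and the last term are negligible by \eqref{e:mass}. The remaining blocks are negligible by Corollary \ref{c:good}(1) and (4). This proves \eqref{e:covariance}.

Let $\mathcal G_{\mathbf j}$ be the law of an array of independent centered Gaussians with variances $\widehat U_a(j_s)$. Gaussian moments are polynomials in the covariance. So Lemma \ref{l:wick} and \eqref{e:covariance} show that each moment of $(y_a(j_s))$, conditional on $\mathbf j$, differs from the same moment of $\mathcal G_{\mathbf j}$ by $o(1)$ in $L^1$.

The variances $\widehat U_a(j_s)$ are tight, and Gaussian laws are determined by their moments. Hence the distance $d$ between the conditional law of $(y_a(j_s))$ and $\mathcal G_{\mathbf j}$ tends to $0$ in probability. By Corollary \ref{c:good}(4), $(\widehat U_a(j_s))_{a,s}$ converges in law to $(\U_s(E_a))_{a,s}$. Thus $(y_a(j_s))$ converges in law to the right side of \eqref{e:main}, and all its moments are bounded.

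The remainder $y_a'=\sqrt NP_0\mathbf u_a$ satisfies $\E y_a'(j_s)^2\le Ct$ by \eqref{e:mass}. This proves convergence in distribution. With $T=N^{\eps/2p}$, it also gives
\[
\E\min\{N\mathbf u_a(j_1)^2,T\}^p\le C\E y_a(j_1)^{2p}+CT^{p-1}t\le C_p.
\]
The complement of $\Omega$ contributes $o(1)$ to both statements. \qed

\section{Scaling limit}\label{s:scaling}

\subsection{The recursive equation}
Let $\nu$ be a law on $\overline\HH^{\,n}$ with a finite moment of order $\beta$, none of whose marginals is $\delta_0$. Let $(w_{k,a})_{a\le n}$, $k\ge1$, be independent samples from $\nu$, independent of $\{\xi_k\}$. For $\z\in\overline\HH^{\,n}$, define $\Phi_\z(\nu)$ to be the law of
\[
\big(-(z_a+Y_a)^{-1}\big)_{a\le n},\qquad Y_a=\sum_k\xi_kw_{k,a}.
\]
By \eqref{e:stable}, $\Im Y_a$ is a multiple of $S$, and $\Re Y_a$ is a difference of multiples of two independent copies of $S$. At least one of them has a density, so $z_a+Y_a\ne0$ almost surely.

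The map $\Phi_\z(\nu)$ is weakly continuous in $(\z,\nu)$ on any family for which $|w|^\beta$ is uniformly integrable. Indeed, the terms with $\xi_k<\varsigma$ are uniformly negligible as $\varsigma\to0$, because
\[
\E\sum_{\xi_k<\varsigma}\min\{\xi_k|w_k|,1\}\le C\E\min\{|w|^\beta,\varsigma^{1-\beta}|w|\}.
\]

We call a fixed point of $\Phi_\z$ a \emph{solution at $\z$}. It is \emph{nondegenerate} if $\E(\Im w_a)^\beta>0$ for all $a$. In that case $\Im w_a>0$ almost surely. Moreover, $|z_a+Y_a|^{-1}\le1/\Im Y_a$ and \eqref{e:stable} give
\begin{equation}\label{e:moments}
\E|w_a|^p\le C_p\big(\E(\Im w_a)^\beta\big)^{-p/\beta}\qquad\text{for all }p>0.
\end{equation}
By \eqref{e:rde}, $\nu_\star(\z)$ is a nondegenerate solution for $\z\in\HH^n$.

\begin{lem}\label{l:tight}
Uniformly on bounded subsets of $\HH$, we have $\E|R_\star(z)|^\beta\ge c$ and $\P(|R_\star(z)|>x)\le C/x$.
\end{lem}

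\begin{proof}
Set $\sigma^\beta=\E|R_\star(z)|^\beta$ and $Y=\sum_k\xi_kR_k(z)$. By \eqref{e:stable}, $|Y|$ is stochastically dominated by $C\sigma S$. So $\sigma^\beta=\E|z+Y|^{-\beta}\ge c(1+\sigma)^{-\beta}$, which gives $\sigma\ge c$.

One of $(\Re R_\star)_+$, $(\Re R_\star)_-$, $\Im R_\star$ has $\beta$-th moment at least $\sigma^\beta/3$. Hence $\Re Y$ or $\Im Y$ has a density bounded by $C/\sigma$. Thus $\P(|z+Y|<1/x)\le C/x$.
\end{proof}

In particular, the variables $|R_\star(z)|^\beta$ are uniformly integrable on bounded sets. So every sequence $\nu_\star(\z)$ with $\z\to\z_0\in\overline\HH^{\,n}$ has a weak limit point, and each limit point is a solution at $\z_0$.

\subsection{Uniqueness}

\begin{prop}\label{p:rigid}
Let $z\in\overline\HH$. If the law of $(w,w')$ is a nondegenerate solution at $(z,z)$, then $w=w'$ almost surely.
\end{prop}

\begin{proof}
Realize $w=-(z+Y)^{-1}$ and $w'=-(z+Y')^{-1}$, where $Y=\sum\xi_kw_k$ and $Y'=\sum\xi_kw_k'$, and the pairs $(w_k,w'_k)$ are independent copies of $(w,w')$. Set $V=\Im(z+Y)$ and $V'=\Im(z+Y')$. Define
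\[
\rho=\frac{|w-w'|}{\sqrt{\Im w\Im w'}}=\frac{|Y-Y'|}{\sqrt{VV'}},
\]
and let $\rho_k$ be the same function of $(w_k,w_k')$. Write $r=|w-w'|$, $r_k=|w_k-w'_k|$, and $y_k=\xi_k\Im w_k$. The variables $r$, $1/V$, and $1/V'$ have all moments, by \eqref{e:moments} and \eqref{e:stable}.

\emph{Step 1: $\rho$ has all moments.} We have $\xi_kr_k/\sqrt{VV'}\le\rho_k$ for each $k$. Hence
\[
\rho\le\big(1+(VV')^{-1/2}\big)T,\qquad T=\sum_k\min\{\rho_k,\xi_kr_k\}.
\]
By \eqref{e:stable}, $T$ has all moments of order less than $\beta$, and so does $\rho$ by H\"older's inequality. For $p>\beta$,
\[
\E\sum_k\min\{\rho_k,\xi_kr_k\}^p=\frac p{p-\beta}\,\E\big[r^\beta\rho^{p-\beta}\big].
\]
Suppose that $\E\rho^s<\infty$ for some $s>0$. Then this quantity is finite for $\beta<p<s+\beta$. It follows that $\E T^p<\infty$ for such $p$, by subadditivity if $p\le1$ and by Rosenthal's inequality if $p>1$. Thus $\rho$ has all moments of order less than $s+\beta$, and we iterate.

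\emph{Step 2: a convexity inequality.} Set $\vartheta_k=(w_k-w_k')/\Im w_k'$. Then $Y-Y'=\sum_k\xi_k(\Im w_k')\vartheta_k$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{e:convex}
\rho^2\le\frac{\Im Y'}{V'}\cdot\frac1V\sum_ky_k\rho_k^2\le\frac1V\sum_ky_k\rho_k^2.
\end{equation}
If the right side is finite, equality in the first bound forces all the $\vartheta_k$ to coincide.

\emph{Step 3: an invariant weight.} For $x,\tilde x\in\HH$ and $\xi>0$, define
\[
\mathcal J(\xi,x,\tilde x)=\frac{\xi\Im x\Im\tilde x}{|1-\xi x\tilde x|^2},\qquad h(x)=\int\E\mathcal J(\xi,x,\tilde w)\,\Lambda(d\xi).
\]
Here $(\tilde w,\tilde\rho)$ is an independent copy of $(w,\rho)$. The kernel is symmetric in $x$ and $\tilde x$. From $|1-\xi x\tilde x|\ge|x|(\Im(-1/x)+\xi\Im\tilde x)$ we get $\mathcal J\le1/4$. Therefore $\mathcal J\le4\min\{1,\xi|x\tilde x|\}$, and $0<h(x)\le C|x|^\beta$. By Step 1, $\E[h(w)\rho^2]<\infty$.

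Since $w=-(z+Y)^{-1}$, we have $\mathcal J(\xi,w,\tilde w)=V\xi\Im\tilde w/|z+Y+\xi\tilde w|^2$. Apply the Mecke formula first to the point $j$ and then to the point $k$:
\begin{align*}
\E\Big[\frac{h(w)}V\sum_ky_k\rho_k^2\Big]
&=\E\sum_{j\ne k}\frac{y_jy_k\rho_k^2}{|z+Y|^2}
=\int\E\Big[\frac{(\Im Y)\,\xi(\Im\tilde w)\,\tilde\rho^2}{|z+Y+\xi\tilde w|^2}\Big]\Lambda(d\xi)\\
&\le\int\E\big[\mathcal J(\xi,w,\tilde w)\tilde\rho^2\big]\Lambda(d\xi)=\E\big[h(w)\rho^2\big].
\end{align*}
So both inequalities in \eqref{e:convex} are almost surely equalities between finite quantities.

\emph{Step 4: conclusion.} If $\Im z>0$, then $\Im Y'<V'$. So $\sum_ky_k\rho_k^2=0$, and we are done.

Let $\Im z=0$. The $\vartheta_k$ are i.i.d.\ and coincide, so they equal a constant $\vartheta$. Then $Y-Y'=\vartheta V'$, and by equality in law $(w-w')/\Im w'=\vartheta$ as well. Hence
\[
\vartheta=\frac{ww'(Y-Y')}{|w'|^2V'}=\vartheta\,\frac{w}{\overline{w'}}.
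\]
As $w$ and $w'$ lie in $\HH$, we have $w\ne\overline{w'}$. Therefore $\vartheta=0$.
\end{proof}

\begin{cor}\label{c:unique}
For each $\z\in\overline\HH^{\,n}$, there is at most one nondegenerate solution at $\z$.
\end{cor}

\begin{proof}
The couplings of two such solutions form a convex, weakly compact set. The map $\Phi_{(\z,\z)}$ sends this set continuously into itself. By the Schauder--Tychonoff theorem, it has a fixed point. Apply Proposition \ref{p:rigid} to each pair of corresponding coordinates.
\end{proof}

\subsection{Proof of Proposition \ref{p:boundary}}
Fix $E\in\R$. The function $\tau$ is continuous and bounded on the connected sets $\{z\in\HH:|z-E|<r\}$. So its limit values as $z\to E$ form an interval. Each positive limit value equals $\E(\Im w)^\beta$ for a nondegenerate solution at $E$. By Corollary \ref{c:unique}, there is at most one positive limit value. The interval is therefore a point. Hence $\tau$ extends continuously to $\overline\HH$, and uniform integrability gives $\D=\{E:\tau(E)>0\}$. This proves (1).

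Let $E\in\D$. As $z,z'\to E$, every limit point of the law of $(R_\star(z),R_\star(z'))$ is a nondegenerate solution at $(E,E)$. By Proposition \ref{p:rigid}, $R_\star(z)-R_\star(z')\to0$ in probability. By \eqref{e:moments}, the convergence holds in every $L^p$. This gives the continuous extension, and $\nu_\star(\z)$ is a nondegenerate solution for all $\z\in(\HH\cup\D)^n$.

The formula for $\varrho_\alpha$ follows by Stieltjes inversion. In law, $R_\star(E)=-(E+Y)^{-1}$ with $\Im Y$ a positive multiple of $S$. Its imaginary part lies in $(0,1/\Im Y]$, and $S$ is unbounded. So it is not constant, which proves (2).

For $z=\iu\eta$, the law of $(R_\star(z),-\overline{R_\star(z)})$ is a solution at $(z,z)$. By Proposition \ref{p:rigid}, $R_\star(\iu\eta)$ is purely imaginary. Then $\tau(\iu\eta)\ge c$ by Lemma \ref{l:tight}, so $0\in\D$. In the limit, $\Im R_\star(0)$ has the law of a multiple of $1/S$, as was shown in \cite{BCC}. Since $\E S^{-1}=\int_0^\infty e^{-x^\beta}dx=\Gamma(1+2/\alpha)$,
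\begin{equation}\label{e:median}
\U_\star(0)\overset d=\frac1{\Gamma(1+2/\alpha)S}.
\end{equation}

Finally, let $\alpha\ge1$ and suppose that $E\notin\D$. Write $R_\star(z)=-(z+Y)^{-1}$ and $\Im Y=(\Gamma(1-\beta)\tau(z))^{1/\beta}S_z$, where $S_z$ has the law of $S$. Since $\Im R_\star\ge|R_\star|^2\Im Y$, we have $\E[|R_\star(z)|^\alpha S_z^\beta]\le C$. Let $(w,S)$ be a joint limit point in law of $(R_\star(z),S_z)$ as $z\to E$. Then $w$ is a real solution at $E$, and Fatou's lemma gives $\E[|w|^\alpha S^\beta]<\infty$.

The variable $w$ takes both signs. Indeed, if $w\ge0$, then $Y_0=\sum\xi_kw_k$ is unbounded above, so $-(E+Y_0)^{-1}<0$ with positive probability. The case $w\le0$ is symmetric. Hence $Y_0$ has a continuous positive density on $\R$, and $\P(2^l<|w|\le2^{l+1})\ge c2^{-l}$ for $l\ge1$. By \eqref{e:lowertail}, $\P(S^\beta\le c'l^{\beta-1})\le4^{-l}$ for small $c'$. Therefore, for some $l_0$,
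\[
\E\big[|w|^\alpha S^\beta\big]\ge c\sum_{l\ge l_0}2^{(\alpha-1)l}l^{\beta-1}=\infty.
\]
This contradiction proves (3). \qed

\section{Local law}\label{s:local}

In this section all spectral parameters lie in $\K_N$. Set $M=\lfloor N^{\omega/2}\rfloor$. Let $X^{[l]}$ be the minor of $X$ with the first $l$ indices removed, and $G^{[l]}$ its resolvent. Let $\E_l$ denote expectation conditional on $X^{[l]}$. Define
\[
\Theta(z)=\frac1N\sum_j\min\{\Im G_{jj}(z),1\}.
\]
All resolvent entries are $N^2$-Lipschitz on $\K_N$. So the estimates below that hold with overwhelming probability at fixed spectral parameters extend to all of them, by a union bound over an $N^{-10}$-net. Only the constants change.

\subsection{Sampling}

\begin{lem}\label{l:sampling}
Let $f\colon\mathbb C^n\to[-1,1]$ be $1$-Lipschitz. With overwhelming probability, uniformly in $f$, $\z$, and $\kappa$,
\[
\Big|\int f\,d\nu_N(\z)-\frac1M\sum_{l=1}^M\E_lf\Big(\big(G^{[l-1]}_{ll}(z_a)\big)_a\Big)\Big|\le N^{-\omega/5}.
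\]
\end{lem}

\begin{proof}
Let $f_l=f((G^{[l-1]}_{ll}(z_a))_a)$. The variables $f_l-\E_lf_l$ are martingale differences as $l$ decreases. By Azuma's inequality, their average exceeds $N^{-\omega/5}/3$ in absolute value with probability at most $2\exp(-cN^{\omega/10})$.

It remains to compare $M^{-1}\sum_lf_l$ with $\int f\,d\nu_N$. By exchangeability, we may fix $X$ and relabel its indices by a uniform permutation. Given the indices that receive the labels $1,\dots,l-1$, the next one is uniform among the rest. By \eqref{e:minor}, the conditional mean of $f_l$ is then $\int f\,d\nu_N+O(N^{-\omega/2})$. A second application of Azuma's inequality completes the proof.
\end{proof}

\subsection{Bounds on resolvent entries}

\begin{lem}\label{l:smallball}
Fix $\theta\in(0,1)$. Let $g$ be the resolvent at $z=E+\iu\eta\in\K_N$ of a deterministic real symmetric matrix of dimension between $N/2$ and $N$. Assume that $\sum_j\min\{\Im g_{jj},1\}\ge\theta N$. Let $x$ have independent entries with the law of $H_{12}+\kappa$. Then, for $1\le s\le N^{\omega/2}$,
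\[
\P\Big(x^*(\Im g)x<\frac\theta{16s^2}\Big)\le C\exp(-cs^\beta).
\]
\end{lem}

\begin{proof}
Set $\varphi_j=(\Im g)^{1/2}e_j$, so that $x^*(\Im g)x=\|\sum_jx_j\varphi_j\|^2$. Let $P$ be the orthogonal projection on a subspace $\mathcal F$ of dimension at most $\theta N\eta/2$. Since $\|\Im g\|\le1/\eta$, we have $\sum_j\|P\varphi_j\|^2\le\theta N/2$. Hence $\sum_j\min\{\dist(\varphi_j,\mathcal F)^2,1\}\ge\theta N/2$, and
\begin{equation}\label{e:pivots}
\#\big\{j:\dist(\varphi_j,\mathcal F)\ge\sqrt\theta/2\big\}\ge\theta N/4.
\end{equation}

Apply \eqref{e:potter} to the intervals $(1/s,2/s]$ and $(3/s,6/s]$. It shows that $x$ can be sampled as follows. Each index is independently declared \emph{active} with probability $c_1s^\beta/N$, for a small constant $c_1$. At an active index, we draw two values that differ by at least $1/s$, and select one of them by a fair coin.

Let $r=\lfloor c_1s^\beta/4\rfloor$. Outside an event of probability $Ce^{-cr}$, there are at least $r$ active indices. List $r$ of them in random order, so that they form a uniform sample without replacement. Call a listed index $j$ a \emph{pivot} if $\varphi_j$ has distance at least $\sqrt\theta/2$ from the span of the vectors listed before it. As $r\le\theta N\eta/2$, \eqref{e:pivots} shows that each listed index is a pivot with conditional probability at least $\theta/4$. So there are at least $\theta r/8$ pivots, outside an event of probability $e^{-cr}$.

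Condition on everything except the coins at the pivots. Two different outcomes of these coins give vectors $\sum_jx_j\varphi_j$ at distance at least $\sqrt\theta/(2s)$, as one sees from the last pivot where they differ. So at most one outcome gives a vector of norm less than $\sqrt\theta/(4s)$. It has probability at most $2^{-\theta r/8}$.
\end{proof}

\begin{lem}\label{l:apriori}
Fix $\theta\in(0,1)$, an integer $p\ge1$, and any sequence $\kappa$. With overwhelming probability, \eqref{e:bounds} holds at every $z\in\K_N$ with $\Theta(z)\ge\theta$. The constants may depend on $\theta$.
\end{lem}

\begin{proof}
By \eqref{e:minor}, if $\Theta(z)\ge\theta$, then every minor with at most $M$ indices removed satisfies the hypothesis of Lemma \ref{l:smallball} with $\theta/2$. The Schur complement formula gives $|G_{jj}|\le1/(x^*\Im G^{(j)}x)$, where $x$ is the $j$-th column of $X$ without its diagonal entry. This column is independent of $G^{(j)}$. Taking $s=(\log N)^{2/\beta}$ in Lemma \ref{l:smallball} gives $\max_j|G_{jj}|\le K$, where $K=(\log N)^C$.

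The same lemma gives $\E_l\min\{|G^{[l-1]}_{ll}|,K\}^p\le C_p$ for all $l\le M$, when $\Theta(z)\ge\theta$. Apply Lemma \ref{l:sampling} to $f(w)=\min\{|w|,K\}^p/(pK^p)$. The second bound in \eqref{e:bounds} follows, since $K^pN^{-\omega/5}\to0$.
\end{proof}

\subsection{The Schur complement}
Set $\kappa_0=-\E[H_{12};|H_{12}|\le1]$. By \eqref{e:potter}, $N\kappa_0^2\to0$.

\begin{lem}\label{l:schur}
Let $g$ be the resolvents of a sequence of deterministic real symmetric matrices of dimension $N-o(N)$, and let $\z=\z_N\in\K_N^n$ converge to $\z_0$. Assume that $N^{-1}\sum_j|g_{jj}(z_a)|\le C$. Assume also that the empirical law of $(g_{jj}(z_a))_a$ converges to a law $\nu$ with $\int\Im w_a\,d\nu>0$ for all $a$. Let $x_0$ and the entries of $x$ be independent copies of $H_{12}+\kappa_0$. Then
\[
\Big(\big(x_0-z_a-x^*g(z_a)x\big)^{-1}\Big)_{a\le n}
\]
converges in law to $\Phi_{\z_0}(\nu)$.
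\end{lem}

\begin{proof}
Write $x_j=h_j+\kappa_0$, and note that $x_0\to0$ in probability.

We first show that the off-diagonal part of the quadratic form tends to $0$ in probability. Fix $T\ge1$ and set $x_j'=h_j1_{\{|h_j|\le T\}}+\kappa_0$. Then $x=x'$ with probability at least $1-2T^{-\alpha}$. By \eqref{e:karamata} and the choice of $\kappa_0$, the mean and the variance of $x_j'$ are both $O_T(1/N)$. Expanding around the mean and using the Ward identity,
\[
\E\Big|\sum_{i\ne j}x_i'x_j'g_{ij}\Big|^2\le\frac{C_T}{N^2}\sum_{i,j}|g_{ij}|^2\le\frac{C_T}{N\Im z_a}\longrightarrow0.
\]
Now let $T\to\infty$.

Next consider $\sum_jx_j^2g_{jj}(z_a)$. By \eqref{e:karamata}, the terms with $|h_j|\le\varsigma$ have expected absolute sum at most $C\varsigma^{2-\alpha}+o(1)$. Also by \eqref{e:karamata}, the points $(x_j^2,(g_{jj}(z_a))_a)$ with $|h_j|>\varsigma$ converge to a Poisson process with intensity $\Lambda\otimes\nu$, restricted to $\xi>\varsigma^2$. Letting $\varsigma\to0$, the sums converge jointly in law to $(Y_a)_a$. Since $\Im Y_a>0$, we may take reciprocals.
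\end{proof}

\subsection{Proof of Theorem \ref{t:local}}
We enlarge $\K$ so that, for some $A\ge1$, it lies in $\{\Im z\le A\}$ and contains the vertical segment from each of its points to height $A$. We first take $\kappa=\kappa_0$.

\emph{Step 1.} Fix $\theta,\varsigma\in(0,1)$. We claim that, with overwhelming probability, \eqref{e:law} holds for all $\z\in\K_N^n$ with $\min_a\Theta(z_a)\ge\theta$.

Let $f^{(1)},f^{(2)},\dots$ be $1$-Lipschitz functions bounded by $1$ whose integrals determine a probability measure. Let $\Omega_N$ be the event that the estimate of Lemma \ref{l:sampling}, with twice the error, holds for all $\z$ and $f^{(1)},\dots,f^{(N)}$, and that the conclusion of Lemma \ref{l:apriori} holds with $p=1$. This event has overwhelming probability. We show that, for large $N$, the claim holds on all of $\Omega_N$.

Suppose not. Along a subsequence, choose realizations of $X$ in $\Omega_N$ and points $\z_N$ that violate the claim. Passing to a further subsequence, $\z_N\to\z_0\in\K^n$ and $\nu_N(\z_N)\to\nu$. The limit has a finite first moment, and $\int\Im w_a\,d\nu\ge\theta$. By \eqref{e:minor}, the minors $X^{[l]}$ satisfy the hypotheses of Lemma \ref{l:schur} with the same $\nu$, for any sequence $l=l(N)\le M$. Hence, for each $i$,
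\[
\E_lf^{(i)}\Big(\big(G^{[l-1]}_{ll}(z_{N,a})\big)_a\Big)\longrightarrow\int f^{(i)}\,d\Phi_{\z_0}(\nu),
\]
uniformly in $l\le M$. The sampling estimate now gives $\nu=\Phi_{\z_0}(\nu)$. By Corollary \ref{c:unique}, $\nu=\nu_\star(\z_0)$. But $\nu_\star(\z_N)\to\nu_\star(\z_0)$ by Proposition \ref{p:boundary}, which contradicts the choice of $\z_N$.

\emph{Step 2.} Let $z=E+\iu A\in\K$. Jensen's inequality for the spectral measure of $e_l$ gives
\[
\Im G^{[l-1]}_{ll}(z)\ge\frac A{A^2+\|(X^{[l-1]}-E)e_l\|^2}.
\]
The norm in the denominator is independent of $X^{[l]}$, and it is tight by \eqref{e:karamata}. So Lemma \ref{l:sampling} gives $\Theta(z)\ge c_0$ for all such $z$, with overwhelming probability, for some $c_0>0$.

By Proposition \ref{p:boundary}, we may choose $\theta\in(0,c_0)$ with $\E\min\{\Im R_\star(z),1\}\ge4\theta$ on $\K$. Apply Step 1 with $n=1$ and $\varsigma=\theta$. With overwhelming probability, $\Theta(z)\ge\theta$ implies $\Theta(z)\ge3\theta$ for all $z\in\K_N$. Since $\Theta$ is continuous along vertical segments and is at least $\theta$ at height $A$, we get $\Theta\ge3\theta$ on all of $\K_N$. Step 1 now gives \eqref{e:law} for $\kappa=\kappa_0$.

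\emph{Step 3.} Changing $\kappa$ is a rank one perturbation. By \eqref{e:rank}, it changes $\Theta(z)$ and $\nu_N(\z)$ by $O(N^{-\omega})$. So \eqref{e:law} and the bound $\Theta\ge\theta$ hold for every sequence $\kappa$. Lemma \ref{l:apriori} then gives \eqref{e:bounds}. \qed

\end{document}
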